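\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}

\def\bfk{\mathbf{k}}
\def\bfK{\mathbf{K}}
\def\bfL{\mathbf{L}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\bbP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ret}{ret}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial degree growth]{On the exponent of polynomial degree growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational transformation of a variety of any dimension, in
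characteristic $0$, whose degrees grow subexponentially. We prove that
$\deg(f^n)\asymp n^\ell$ for an integer $\ell$ if $f$ confines its
singularities, or if $f$ is regular on an invariant Zariski open subset. In
particular, this holds for every zero entropy automorphism of every algebraic
variety, complete or not.
\end{abstract}

\maketitle

\section{Degree sequences}\label{par:Intro}

Fix a normal projective variety $X$ of dimension $d$ over an algebraically
closed field of characteristic $0$, and an ample divisor $H$ on $X$. A dominant
rational map $f\colon X\dashrightarrow X$ has {\bf degree}
\begin{equation}
\deg(f)=(f^*H\cdot H^{d-1}).
\end{equation}
Up to multiplicative constants, the sequence $(\deg(f^n))$ is submultiplicative
and depends neither on $H$ nor on the birational model $X$
(see~\cite{DS,Dang}). We say that $f$ has {\bf zero entropy} if
$\lambda_1(f)=\lim \deg(f^n)^{1/n}$ is equal to $1$. Such a map is birational.

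Which growth rates occur in zero entropy? For surfaces, they are $1$, $n$ and
$n^2$ (see~\cite{DF}). In higher dimension one expects
\begin{equation}\label{eq:goal}
\deg(f^n)\asymp n^\ell \quad \text{for some integer } \ell\geq 0,
\end{equation}
where $\asymp$ means that the ratio stays between two positive constants.
The integrality of the exponent is the zero entropy case of a conjecture of
Silverman \cite[Conjecture~2]{Silverman}; see also
\cite[Question~3.2]{CantatICM}. The general results are one-sided. Cantat and
Xie~\cite{CX} gave an explicit, very slowly growing lower bound for unbounded
degree sequences. For automorphisms of affine varieties, Urech's argument gives
a lower bound of order $n^{1/d}$ for $\max_{j\leq n}\deg(f^j)$
(see~\cite{Urech,CX}). Recently, Hu~\cite{Hu} proved the upper bound
$\deg(f^n)=O(n^{2d-2})$, leaving the integrality open.

The estimate~\eqref{eq:goal} follows from linear algebra when the degrees are
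governed by the powers of one matrix, as for automorphisms of projective
varieties or for monomial maps~\cite{Lin}. We prove it for two large classes
in which no such matrix is given. We say that $f$ {\bf confines its
singularities} if the number of hypersurfaces contracted by $f^n$ is bounded
independently of $n\geq 0$. The following statements hold in every dimension
(see Theorem~C in \S~\ref{par:Integrality}).
\begin{itemize}
\item Every birational transformation of zero entropy that confines its
singularities satisfies~\eqref{eq:goal}. In particular, the degrees of an
automorphism of an arbitrary irreducible variety grow either exponentially or
like an integral power of $n$.
\item Every dominant morphism $f\colon U\to U$ of zero entropy, where $U$ is an
irreducible quasi-projective variety, satisfies~\eqref{eq:goal}.
\end{itemize}
Confinement is a geometric form of the integrability test of~\cite{GRP}. It
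holds for all pseudo-automorphisms of open varieties (see~\cite{LU}). Examples
are the discrete Painlev\'e equations~\cite{Sakai}, with the time and the
parameters regarded as coordinates. In both classes degree growth can be
produced at infinity, by hypersurfaces which are contracted forever.

The proof has three steps. First, Birkar's boundedness theorems give a quotient
of $f$ on which no hypersurface is lost at infinity (Theorem~A,
\S~\ref{par:Primitive}). The main step comes next: above each periodic divisor
of a quotient, we find one divisor whose orbit has polynomial behaviour
(Theorem~B, \S~\ref{par:Valuations}). Finally, the negativity lemma shows that
one such divisor in each fiber is enough to measure the degrees. The orbits of
the other divisors at infinity never have to be understood.

We do not prove~\eqref{eq:goal} for all maps of zero entropy.
Remark~\ref{rem:open} describes the remaining case.

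\section{Primitive transformations}\label{par:Primitive}

\subsection{Twisted transformations}
Our induction passes to the generic fiber of an invariant fibration, on which
$f$ acts semilinearly. So, as in~\cite{AX}, we work with twisted maps.

Let $\bfk$ be any field of characteristic $0$. Let $\bfK/\bfk$ be a finitely
generated extension of transcendence degree $d$, with $\bfk$ algebraically
closed in $\bfK$. A {\bf model} is a normal projective $\bfk$-variety with
function field $\bfK$. A {\bf prime divisor} of $\bfK/\bfk$ is a prime divisor
$E$ of some model, identified with its valuation $\ord_E$. Two models share all
but finitely many of their prime divisors.

By a {\bf b-divisor} we always mean a $\Q$-Cartier divisor $D$ on some model,
identified with its pull-backs to higher models; we say that $D$ lives on these
models. Its trace on a model $X$ is $D_X=\sum_{E\subset X}\ord_E(D)E$. Writing a
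multiple of $D$ as a difference of very ample divisors, one finds $m\geq 1$ and
finitely many $a_i,b_j\in\bfK^*$ such that
\begin{equation}\label{eq:maxmax}
m\, w(D)=\max_i w(a_i)-\max_j w(b_j)
\end{equation}
for all real valuations $w$ of $\bfK/\bfk$.

A {\bf twisted transformation} $f$ of $\bfK/\bfk$ is given by an automorphism
$\sigma$ of $\bfK$ with $\sigma(\bfk)=\bfk$. It acts on valuations by
$f_*w=w\circ\sigma$, and on b-divisors in such a way that $w(f^*D)=(f_*w)(D)$.
Given an ample divisor $H$ on a model, we set $H_n=(f^n)^*H$ and
$\deg(f^n)=(H_n\cdot H^{d-1})$ for $n\in \Z$. We say that $f$ has zero entropy
if $\deg(f^n)\leq e^{o(|n|)}$ as $n\to\pm\infty$. This agrees with
\S~\ref{par:Intro}, because $\deg(f^{-n})=O(\deg(f^n)^{d-1})$ by the
Khovanskii--Teissier inequalities.

A {\bf factor} of $f$ is a $\sigma$-invariant field
$\bfk\subset \bfL\subset\bfK$ which is algebraically closed in $\bfK$. We say
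that $f$ is {\bf primitive} if $d\geq 1$ and its only factors are $\bfk$
and~$\bfK$. A prime divisor $E$ of $\bfK/\bfk$ is either trivial on $\bfL$, or
restricts to $m_E\ord_v$ for some prime divisor $v$ of $\bfL/\bfk$ and some
integer $m_E\geq 1$. In the second case we say that $E$ is {\bf above} $v$.

\begin{lem}\label{lem:factor}
If $f$ has zero entropy and $\bfL$ is a factor, the induced twisted
transformations of $\bfL/\bfk$ and $\bfK/\bfL$ have zero entropy.
\end{lem}

\begin{proof}
Choose a morphism $\pi\colon X\to Y$ between models of $\bfK$ and $\bfL$, and
ample divisors $H$ on $X$ and $A$ on $Y$ with $H-\pi^*A$ ample. Set
$e=\dim Y$; we may assume $0<e<d$. The two degree sequences are proportional to
\[
((f^n)^*\pi^*A\cdot (\pi^*A)^{e-1}\cdot H^{d-e})
\quad\text{and}\quad
(H_n\cdot(\pi^*A)^e\cdot H^{d-e-1}).
\]
Both numbers are at most $\deg(f^n)$.
\end{proof}

\begin{thmA}
Let $f$ be a primitive twisted transformation of zero entropy. There are a
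model $Y$ and a set $T$ of prime divisors such that $f_*T=T$, and $T$ consists
of all the prime divisors of $Y$ and finitely many others.
\end{thmA}

\subsection{Adjoint divisors and curves}
In this paragraph $\bfk$ is algebraically closed. Let $M$ be a nef b-divisor,
living on a smooth model $X$. Whether $K_X+M$ is big, or pseudo-effective, does
not depend on $X$, and we simply write $K+M$. If $K+M$ is pseudo-effective, let
$S(M)$ be the set of prime divisors of $X$ which are not components of the
negative part of the divisorial Zariski decomposition of $K_X+M$
(see~\cite[Chapter~III]{Nakayama}). Set
\begin{equation}
\rho(M)=\rho(X)-\#\{E\subset X \mid E\notin S(M)\},
\end{equation}
where $\rho(X)$ is the Picard number. On a higher smooth model all exceptional
divisors belong to the negative part, so $S(M)$ and $\rho(M)$ do not depend
on~$X$. The components of the negative part are numerically independent, so
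$\rho(M)\geq 0$. If $M'-M$ is nef, then
\begin{equation}\label{eq:monotone}
S(M)\subset S(M') \quad\text{and}\quad
\rho(M')-\rho(M)=\#(S(M')\setminus S(M)).
\end{equation}

Consider an irreducible covering family of non-constant morphisms $C\to X$,
where the curves $C$ are smooth and projective and $X$ is a smooth model. We
call it a {\bf negative family} on $X$ if
\begin{enumerate}
\item its general member avoids any given closed subset of codimension
$\geq 2$;
\item $(K_Z\cdot \psi_*C)<0$ for every dominant rational map
$\psi\colon X\dashrightarrow Z$ to a smooth projective variety which does not
contract the general member.
\end{enumerate}
In particular $K_X\cdot C\leq -1$. A negative family stays negative on all
higher smooth models, with the same value of $K\cdot C$. We say that finitely
many families {\bf connect} $X$ if every rational function which is constant on
the general members of each of them is constant.

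\begin{lem}\label{lem:curves}
There is a constant $c=c(d)$ with the following property. If $M$ is nef and
$K+M$ is not pseudo-effective, some smooth model carries a negative family such
that $M\cdot C<-K\cdot C\leq c$.
\end{lem}

\begin{proof}
Add a small ample divisor to $M$, and choose a general $\Delta\sim_\Q M$ with
small coefficients. By~\cite{BCHM}, a $(K_X+\Delta)$-minimal model program ends
with a Mori fiber space $X'\to Z'$, and $X'$ is terminal. The general fiber $F$
is a terminal Fano variety. By~\cite{BAB}, $-mK_F$ is very ample and of bounded
degree for some bounded $m$. Let $C$ be the intersection of $\dim F-1$ general
members of $|-mK_F|$. These curves avoid any given subset of codimension
$\geq 2$ in $X'$, the number $-K_{X'}\cdot C$ is bounded, and
$(K_{X'}+\Delta_{X'})\cdot C<0$. On a common resolution of $X$ and $X'$ we
obtain Property~(1) and the two inequalities.

Let $\psi$ be as in Property~(2). The image $\mathcal Q$ of
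$T_F\to\psi^*T_Z$ is a non-zero torsion free quotient of $T_F$. Its degree on
$C$ is positive, because the tangent sheaf of a klt Fano variety is generically
ample (see~\cite{Ou} and \cite[Proposition~3.6]{LL}, applied to a small
$\Q$-factorialization). The normal bundle of $F$ is trivial along $C$, and
$\psi$ is generically a submersion. So $(\psi^*T_Z/\mathcal Q)|_C$ is generically
generated by its sections, and has degree $\geq 0$. Thus
$\deg(\psi^*T_Z|_C)>0$.
\end{proof}

The next proposition is deduced from Birkar's theorems in the Appendix.

\begin{pro}\label{pro:picard}
There are a real number $\delta>0$ and an integer $\rho$, depending only
on $d$, with the following property. Let $M$ be a nef $\Q$-divisor on a smooth
model $X$, with $K_X+M$ big. If $X$ is connected by negative families
satisfying $(K_X+M)\cdot C<\delta$, then $\rho(M)<\rho$.
\end{pro}

\subsection{Proof of Theorem~A}
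Extend $\sigma$ to $\bfK\otimes_\bfk\bar\bfk$. The sets $S(M)$ and the numbers
$\rho(M)$ are computed over $\bar \bfk$, but all the b-divisors $M$ are defined
over $\bfk$, so the sets $S(M)$ are Galois invariant. Note that
$S(f^*M)=f_*^{-1}S(M)$.

It suffices to find a nef and big $M$ such that $K+M$ is big and $S(M)$ is
$f$-invariant. Indeed, the section ring of $K_X+M$ is then finitely generated
by~\cite{BCHM}. Its $\mathrm{Proj}$ is a model $Y$, and $X\dashrightarrow Y$ is
a birational contraction which contracts the negative part. So we can take
$T=S(M)$.

Let $H$ be ample on a smooth model $X$. If $K_X$ is pseudo-effective, then
$S(0)$ is invariant and $S(\eps H)=S(0)$ for small $\eps>0$. Assume now that
$K_X$ is not pseudo-effective. Choose a rational number $q\in(0,1)$ such that
\begin{equation}
c\,(\kappa^{-1}-1)<\delta, \quad\text{where } \kappa=q^{\rho+d+1}.
\end{equation}
For $t>0$, let $\cM_t$ be the set of finite sums $\sum_{j\in\Z}a_jH_j$ with
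rational coefficients $0\leq a_j<tq^{|j|}$. This set is stable under
coefficientwise maximum, and both $f^*$ and its inverse map $\cM_t$ into
$\cM_{t/q}$. Define
\begin{equation}
t_0=\inf\{t \mid K+M \text{ is big for some } M\in\cM_t\},
\qquad t_i=t_0q^{-i}.
\end{equation}
The trace on $X$ of an element of $\cM_t$ is pseudo-effective, of degree at
most $t\sum_j q^{|j|}\deg(f^j)$. This series converges because $f$ has zero
entropy. Hence $0<t_0<+\infty$. If $M\in \cM_t$ and $t<t_0$, then $K+M$ is not
even pseudo-effective, since we may add a small multiple of $H$ to $M$ and stay
in $\cM_t$.

{\sl We claim that $\rho(M)<\rho$ if $M\in\cM_{t_{\rho+1}}$ and $K+M$ is big.}
Let $M'$ be the coefficientwise maximum of the $(f^j)^*M$ for $0\leq j<d$.
Then $\kappa M'\in\cM_{qt_0}$, and Lemma~\ref{lem:curves} provides a negative
family with $\kappa M'\cdot C<-K\cdot C\leq c$. For $0\leq j<d$ we get
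\begin{equation}
(K+M)\cdot f^j(C)\leq (K+M')\cdot C<c\,(\kappa^{-1}-1)<\delta.
\end{equation}
Let $\bfK_j\subset\bfK$ be the field of functions which are constant on the
general members of the families $C,\ldots,f^{j-1}(C)$. It is algebraically
closed in $\bfK$. We have $\bfK_1\neq\bfK$ and
$\bfK_{j+1}=\bfK_1\cap\sigma^{-1}(\bfK_j)$. If $\bfK_{j+1}=\bfK_j$, this field
is a factor, hence is equal to $\bfk$. So the transcendence degree drops at
each step until it vanishes, and $\bfK_d=\bfk$. By Galois descent, the families
$f^j(C)$, $0\leq j<d$, and their conjugates connect a sufficiently high smooth
model over $\bar\bfk$. The claim follows from Proposition~\ref{pro:picard}.

For $1\leq i\leq\rho+1$, choose $M_i\in\cM_{t_i}$ with $K+M_i$ big and
$\rho(M_i)$ maximal. By~\eqref{eq:monotone}, $S(M_i)$ contains $S(M)$ for every
$M\in\cM_{t_i}$ such that $K+M$ is big. Since
$0\leq \rho(M_1)\leq\cdots\leq\rho(M_{\rho+1})<\rho$, there is an index $i$ with
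$S(M_i)=S(M_{i+1})$. This set contains
$S((f^{\pm1})^*M_i)=f_*^{\mp1}S(M_i)$, so it is invariant. \qed

\section{Valuations with polynomial orbits}\label{par:Valuations}

Let $\cF$ be a finite subset of $\bfK^*$. A prime divisor $E$ is
{\bf $\cF$-tame} if, for each $a\in\cF$, the sequence $\ord_E(\sigma^na)$ is
eventually quasi-polynomial. This means that, for large $n$, it is given by a
polynomial on each residue class modulo some integer. Periodic divisors are
$\cF$-tame for every $\cF$.

\begin{thmB}
Let $f$ be a twisted transformation of $\bfK/\bfk$ of zero entropy, $\bfL$ a
factor of $f$, and $v$ a periodic prime divisor of $\bfL/\bfk$. For every finite
set $\cF\subset\bfK^*$, there is an $\cF$-tame prime divisor above $v$.
\end{thmB}

We first construct polynomial orbits for piecewise linear approximations of
$f_*$. Then we show that one of them is shadowed by a true orbit. The use of
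fixed valuations to compute degrees goes back to Favre and Jonsson~\cite{FJ}.

We may replace $\sigma$ by $\sigma^m$ and $\cF$ by
$\bigcup_{0\leq j<m}\sigma^j\cF$. So we assume that $v$ is fixed. Let
$R\subset\bfL$ be its valuation ring and $\varpi$ a uniformizer.

\subsection{Reduction to rationally connected fibers}
Suppose first that the models of $\bfK/\bfL$ are not uniruled, so that their
canonical class is pseudo-effective~\cite{BDPP}. Let $\cX$ be a regular
projective $R$-scheme with function field $\bfK$. Let $S_v$ be the set of
components of its special fiber along which the asymptotic multiplicity of
$K_\cX$ over $R$ vanishes (see~\cite[III.4, III.5]{Nakayama}). As before, $S_v$
does not depend on $\cX$. So it is finite and $f$-invariant.

Moreover, $S_v$ is not empty. Indeed, let $A$ be ample and $\eps>0$ be rational.
For all large and divisible $m$, the divisor $m(K_\cX+\eps A)$ has a section
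which is not divisible by $\varpi$. Its order along some component of the
special fiber is bounded independently of $m$. Hence the asymptotic
multiplicity of $K_\cX+\eps A$ vanishes along some component, and we let
$\eps$ go to $0$. Thus there is a periodic divisor above $v$.

In general, the maximal rationally connected fibration of $\bfK/\bfL$ defines a
factor $\bfL'\supset \bfL$, and $\bfL'/\bfL$ is not uniruled~\cite{GHS}. We
replace $\bfL$ by $\bfL'$, the divisor $v$ by a periodic divisor above it, and
$f$ by an iterate. If $\bfL=\bfK$ we are done. So we assume that {\sl the smooth
models of $\bfK/\bfL$ are rationally connected and of positive dimension}.

\subsection{Piecewise linear approximations}
Let $\cX$ be as above, and let $D=\sum_{i=1}^sD_i$ be a simple normal crossing
divisor on $\cX$ which contains the special fiber. Blowing up strata, we assume
that all non-empty intersections $D_J=\bigcap_{i\in J}D_i$ are connected. Set
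\begin{equation}
\Sigma=\bigcup_{D_J\neq\emptyset}\R_{\geq0}^J\subset\R^s.
\end{equation}
We identify $w\in\Sigma$ with the monomial valuation for which $w(D_i)$ is the
$i$-th coordinate of $w$. A real valuation $z$ which is non-negative on $R$
retracts to the point $\ret(z)=(z(D_i))_i\in\Sigma$, and
\begin{equation}\label{eq:retraction}
z(a)\geq \ret(z)(a)\quad\text{if $a$ is regular on } \cX\setminus D,
\end{equation}
with equality if $a$ is a unit on $\cX\setminus D$. Define
$\Phi\colon\Sigma\to\Sigma$ by $\Phi(w)=\ret(f_*w)$. By~\eqref{eq:maxmax},
$\Phi$ is continuous, and it is linear with rational coefficients on each cone
of a finite rational subdivision of $\Sigma$. It preserves the linear form
$w\mapsto w(\varpi)$.

Write $w=w^{\rm v}+w^{\rm h}$, where $w^{\rm v}$ collects the coordinates that
correspond to components of the special fiber. The compact polyhedron
\[
\Delta=\{w\in\Sigma\mid w(\varpi)=1,\ w^{\rm h}=0\}
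\]
is the dual complex of the special fiber. {\sl It has the rational homology of a
point.} To see this, lift to $R$ a transcendence basis of its residue field.
Then $R$ becomes the local ring of a closed point of a smooth curve over some
field. Over the algebraic closure of this field the dual complex is
contractible, by \cite[Theorem~4]{dFKX}, and $\Delta$ is its quotient by a
finite group.

\begin{lem}\label{lem:pseudo}
There is a sequence $(w_n)_{n\geq0}$ in $\Sigma$ such that $\Phi(w_n)=w_{n+1}$
and one of the following holds:
\begin{itemize}
\item[(i)] $w_n(\varpi)=1$, and the coordinates of $w_n$ are polynomials in $n$
with rational coefficients;
\item[(ii)] $w_n(\varpi)=0$, and $w_n=\lambda^nw_0$ with $\lambda>1$ and
$w_0\neq0$.
\end{itemize}
\end{lem}

The Laurent expansion used in the proof is modelled on Kohlberg's construction
of invariant half-lines~\cite{Kohlberg}.

\begin{proof}
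Denote by $|\cdot|$ the sum of the coordinates. For $N\geq 1$, the compact
polyhedron $\Sigma_N=\{w\in\Sigma\mid w(\varpi)=1,\ |w^{\rm h}|\leq N\}$
deformation retracts onto $\Delta$. By the Lefschetz theorem, its continuous
self-map
\[
w\mapsto \Phi(w)^{\rm v}+\frac{N}{\max(N,|\Phi(w)^{\rm h}|)}\,\Phi(w)^{\rm h}
\]
has a fixed point. This point satisfies
\begin{equation}\label{eq:resolvent}
\Phi(w)=w+\eps\, w^{\rm h}, \qquad w(\varpi)=1,
\end{equation}
for some $\eps=\eps_N\geq0$, and $|w^{\rm h}|=N$ if $\eps_N>0$.

If some $\eps_N$ vanishes, then $\Phi$ has a fixed point with $w(\varpi)=1$,
hence a rational one, and (i) holds. Otherwise, the $\eps_N$ are positive, and
they are bounded because $|\Phi(w)|=O(|w|)$. Along a subsequence they converge
to some $\eps_\infty$, and the fixed points stay in one closed rational cone
$\tau$ on which $\Phi$ agrees with a rational matrix $\Lambda$. If
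$\eps_\infty>0$, a limit of the points $w/N$ gives (ii), with
$\lambda=1+\eps_\infty$.

Suppose that $\eps_\infty=0$. Equation~\eqref{eq:resolvent} and the condition
$w\in\tau$ form a system of linear equations and inequalities with coefficients
in $\Q[\eps]$, which is solvable for arbitrarily small $\eps>0$. By
Fourier--Motzkin elimination, it has a solution over the field $\Q(\eps)$,
ordered so that $\eps$ is a positive infinitesimal. Expand this solution as
$w(\eps)=\sum_{i\geq -m}u_i\eps^i$. Since $w(\eps)^{\rm v}$ is bounded,
\[
(\Lambda-\mathrm{Id})w(\eps)=\eps\, w(\eps)+O(\eps).
\]
So $(\Lambda-\mathrm{Id})u_i=u_{i-1}$ for $i\leq0$, and the vectors
\[
w_n=\sum_{j=0}^m\binom nj u_{-j}
\]
satisfy $\Lambda w_n=w_{n+1}$ and $w_n(\varpi)=1$. If a linear form $l$ is
non-negative on $\tau$, the first non-zero term of the list
$l(u_{-m}),\ldots,l(u_0)$, if there is one, is positive. Hence $w_n\in\tau$ for
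large $n$. Shifting the index, we get (i).
\end{proof}

\subsection{A limit valuation}
For each finite set $I\subset\bfK^*$, choose $(\cX,D)$ such that the elements of
$I$ are units on $\cX\setminus D$, and a sequence $(w^I_n)$ as in
Lemma~\ref{lem:pseudo}. For every $a\in\bfK^*$, the sign of $w_n^I(a)$ is
constant for large $n$. Fix an ultrafilter on the set of all $I$ which contains
each of the sets $\{I\mid I\supset I_0\}$. The words ``almost all $I$'' refer to
this ultrafilter. The set
\[
\cO=\{a\in\bfK\mid \text{for almost all $I$, $w_n^I(a)\geq0$ for all large $n$}\}
\]
is a valuation ring of $\bfK$. Let $\nu$ be its valuation, which may have higher
rank. The sign of $\nu(a)$ is the eventual sign of $w_n^I(a)$ for almost all
$I$. If $a\in I$, then $w^I_n(\sigma a)=w^I_{n+1}(a)$ by~\eqref{eq:retraction}.
Hence $\sigma(\cO)=\cO$.

The same case of Lemma~\ref{lem:pseudo} occurs for almost all $I$. The ring
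$\cO'=\cO\cap\bfL$ is $R$ in case (i) and $\bfL$ in case (ii). Let $\bfk'$ be
its residue field. By Abhyankar's inequality, we can choose three finite
families of elements of $\bfK^*$:
\begin{itemize}
\item units $t=(t_j)$ of $\cO$ whose residues form a transcendence basis of the
residue field of $\nu$ over $\bfk'$;
\item elements $x=(x_j)$ whose values span
$(\nu(\bfK^*)/\nu(\bfL^*))\otimes\Q$;
\item generators $y=(y_j)$ of the extension $\bfK/\bfL$.
\end{itemize}
Set $A=\bfL[t,x,x^{-1},y]$.

\begin{lem}\label{lem:inverse}
For every non-zero $g\in A$, there are $g'\in A$ and $P\in\cO'[t]$ such that
$\nu(P)=0$ and $\nu(gg'-P)>0$.
\end{lem}

\begin{proof}
Some element $h=b\,x^\mu g^m$, with $b\in\bfL^*$ and $m\geq1$, satisfies
$\nu(h)=0$. Its residue is non-zero and algebraic over the field generated by
$\bfk'$ and the residues of $t$. So $\nu(\sum_jP_jh^j)>0$ for some
$P_j\in\cO'[t]$ with $\nu(P_0)=0$. Take $P=P_0$ and
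$g'=-g^{-1}\sum_{j\geq1}P_jh^j$.
\end{proof}

Since $\sigma(\cO)=\cO$, the residues of $\sigma t$ also form a transcendence
basis. So for each $j$ there is a polynomial $Q_j(U,V)$ over $\cO'$, of positive
degree in the single variable $U$ and with leading coefficient $c_j(V)$, such
that
\begin{equation}\label{eq:algebraic}
\nu(c_j(\sigma t))=0,\qquad \nu(Q_j(t_j,\sigma t))>0.
\end{equation}
Let $\cG\subset\bfK^*$ be the finite set which consists of $\cF$, the members of
$t$, $x$, $y$, their images by $\sigma$, the $c_j(\sigma t)$, and those
$Q_j(t_j,\sigma t)$ which are not zero. Choose a non-zero $g\in A$ such that all
elements of $\cG$ are units of $A[1/g]$. In particular
$\sigma(A)\subset A[1/g]$. Let $g'$ and $P$ be given by Lemma~\ref{lem:inverse}.

Now fix one set $I\supset\cG$, for which the prevailing case of
Lemma~\ref{lem:pseudo} occurs, and for which $w_n:=w_n^I$ eventually has the
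same sign as $\nu$ on $\cG\cup\{P,gg'-P\}$. Shifting the index, we assume that
these signs agree for all $n\geq0$.

\subsection{Shadowing}
For a valuation $z$ which is non-negative on $\cO'[t]$, let
$\mathfrak p(z)\subset\cO'[t]$ be the prime ideal on which $z$ is positive, and
set $e(z)=\dim\cO'[t]/\mathfrak p(z)$. We say that a real valuation $z$ of
$\bfK$ {\bf shadows} $w_n$ if
\begin{equation}
z\geq w_n \text{ on } A \qquad\text{and}\qquad
\mathfrak p(z)=\mathfrak p(w_n).
\end{equation}
The first condition implies that $z=w_n$ on the field $\bfL$. It follows that
$e(z)$ is the transcendence degree over $\bfk'$ of the residues of $t$ for $z$.

\begin{lem}\label{lem:shadow}
For all large $n$, if $z$ shadows $w_n$, then $f_*z$ shadows $w_{n+1}$ and
$z=w_n$ on $\cG$.
\end{lem}

\begin{proof}
Let $n\geq0$ and let $z$ shadow $w_n$. Then $z(P)=w_n(P)=0$ and
$z(gg'-P)\geq w_n(gg'-P)>0$. So $z(gg')=0=w_n(gg')$. Since $z(g)\geq w_n(g)$ and
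$z(g')\geq w_n(g')$, we get $z(g)=w_n(g)$. Therefore $z\geq w_n$ on $A[1/g]$,
with equality on the units of this ring, and in particular on $\cG$.

The elements of $A$ are regular on $\cX\setminus D$. Using the inclusion
$\sigma(A)\subset A[1/g]$ and~\eqref{eq:retraction}, we obtain
\[
f_*z\geq f_*w_n\geq w_{n+1}\quad\text{on } A.
\]
In particular $\mathfrak p(f_*z)\supset\mathfrak p(w_{n+1})$. The
relations~\eqref{eq:algebraic} hold for $z$, because $z=w_n$ on $\cG$. So, in
the residue field of $z$, the residues of $t$ are algebraic over the field
generated by $\bfk'$ and the residues of $\sigma t$. This gives
\[
e(w_n)=e(z)\leq e(f_*z)\leq e(w_{n+1}).
\]
Taking $z=w_n$, we see that the bounded sequence $e(w_n)$ is non-decreasing,
hence eventually constant. From then on, the prime ideals
$\mathfrak p(f_*z)\supset\mathfrak p(w_{n+1})$ have quotients of the same
dimension, so they are equal.
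\end{proof}

\subsection{Proof of Theorem~B}
Shift the index so that Lemma~\ref{lem:shadow} holds for all $n\geq0$. By
induction, $f^n_*w_0$ shadows $w_n$. Thus, for all $n\geq 0$,
\begin{equation}\label{eq:true-orbit}
w_0(\sigma^na)\geq w_n(a)\ \text{ for } a\in A,
\qquad
w_0(\sigma^na)=w_n(a)\ \text{ for } a\in\cG.
\end{equation}

Let us exclude case (ii). The valuation $w_0$ is monomial at a regular point of
some model. On the local ring of this point it is bounded by a constant times
the multiplicity. For fixed $a\in \bfK^*$, the divisors of zeros and poles of
$\sigma^na$ have degree $O(\deg(f^n))$. Hence $|w_0(\sigma^na)|$ grows
subexponentially. In case (ii), $w_0$ is non-trivial on $\bfK$ and trivial on
$\bfL$. So either $w_0(a)>0$ for some non-zero $a\in A$, or $w_0$ is negative on
one of the generators of $A$. In both situations, \eqref{eq:true-orbit} gives
growth at least of order $\lambda^n$, a contradiction.

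So we are in case (i). The monomial valuation $w_0$ has rational weights, hence
is proportional to $\ord_E$ for a prime divisor $E$ above $v$. For $a\in\cF$,
the function $a$ is a unit on $\cX\setminus D$, so $w_n(a)$ is a linear form in
$w_n$. By~\eqref{eq:true-orbit}, $\ord_E(\sigma^na)$ is a polynomial in $n$.
\qed

\section{Integrality of the exponent}\label{par:Integrality}

A set $S$ of prime divisors is {\bf admissible} if $f_*S\subset S$ and $S$
contains all but finitely many prime divisors of some, hence of every, model.

Let $f$ be a birational transformation of $X$, as in \S~\ref{par:Intro}. We say
that $f$ is {\bf weakly stable} if there are an admissible set $S$ and a smooth
model $X_1$ such that, for all $E\in S$ and $n\geq0$, the map
$f^n\colon X_1\dashrightarrow X$ is regular at the generic point of the center
of $E$ on $X_1$. This weakens algebraic stability, since finitely many
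hypersurfaces may be ignored.

\begin{thmC}
Let $f$ be a birational transformation of zero entropy of a normal projective
variety $X$, over an algebraically closed field of characteristic $0$. Assume
that one of the following holds:
\begin{itemize}
\item[(a)] $f$ confines its singularities;
\item[(b)] $f$ restricts to a morphism $U\to U$ for some dense open set
$U\subset X$;
\item[(c)] $f$ is weakly stable.
\end{itemize}
Then there is an integer $\ell\geq0$ such that $\deg(f^n)\asymp n^\ell$.
\end{thmC}

Hu's bound~\cite{Hu} then gives $\ell\leq 2\dim X-2$. The statements of
\S~\ref{par:Intro} follow after normalization. Indeed, an automorphism of a
normal variety permutes its prime divisors, and these differ from the prime
divisors of a projective model by a finite set; so (a) holds.

\subsection{The divisors which measure the degrees}
In this paragraph we return to twisted transformations. On a smooth model, a
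real divisor is {\bf movable} if its numerical class is in the closed convex
cone spanned by the linear systems without fixed component. Given $S$ and $\cF$,
we say that a prime divisor is {\bf good} if it belongs to $S$ or is $\cF$-tame.

\begin{pro}\label{pro:control}
Let $f$ be a twisted transformation of $\bfK/\bfk$ of zero entropy, $S$ an
admissible set, and $\cF\subset\bfK^*$ a finite set. There is a smooth model $W$
on which every non-zero movable real divisor has a good component.
\end{pro}

Here the divisors are not assumed to be effective.

\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial. Let $\bfL\neq\bfk$
be a minimal factor; it may be equal to $\bfK$. By Lemma~\ref{lem:factor},
Theorem~A applies to $\bfL/\bfk$ and provides $Y$ and $T$.

Let $T_0\subset T$ be the set of divisors above which there is no element of
$S$. Since $S$ is admissible, $T_0$ is finite and $f_*^{-1}T_0\subset T_0$. So
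the elements of $T_0$ are periodic. By Theorem~B, there is a good divisor above
each prime divisor of $Y$.

The elements of $S$ which are trivial on $\bfL$ form an admissible set for
$\bfK/\bfL$. The induction hypothesis gives a smooth model $W_\eta$ of
$\bfK/\bfL$. Extend it to a morphism $\pi\colon W\to Y$, where $W$ is a smooth
model of $\bfK/\bfk$. Above all but finitely many prime divisors of $Y$, the
variety $W$ contains an element of $S$. After finitely many blow-ups, which do
not change $W_\eta$, it contains a good divisor above every prime divisor
of~$Y$.

Let $N$ be a movable divisor on $W$ with no good component. Its restriction to
$W_\eta$ is movable, hence zero. So $N$ is vertical. Above each prime divisor
of $Y$, its support misses a component. In other words, its support is very
exceptional over $Y$. The restriction of $N$ to any prime divisor is
pseudo-effective. The general negativity lemma \cite[Lemma~3.3]{Birkar12},
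applied over an uncountable algebraically closed extension of $\bfk$, shows
that $N\leq0$. Since $N$ is pseudo-effective, $N=0$.
\end{proof}

\subsection{Proof of Theorem~C}

\subsubsection{Reduction to (c)}
In case (b), let $X_1\to X$ be a resolution, and let $S$ be the set of prime
divisors whose center on $X$ meets $U$. These data show that $f$ is weakly
stable.

In case (a), let $S_0$ be the set of prime divisors of $X$. Let $S$ be the union
of the forward orbits of those $E\in S_0$ for which $f_*^nE\in S_0$ for
infinitely many $n\geq0$. Any finite subset of $S_0\setminus S$ is contracted by
all large iterates of $f$. So $S_0\setminus S$ is finite, and $S$ is admissible.
There are only finitely many $E$ such that exactly one of $E$ and $f_*E$ belongs
to $S_0$. Each element of $S\setminus S_0$ lies on a finite segment of orbit
joining two consecutive such divisors. So $S\setminus S_0$ is finite, and we
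take for $X_1$ a smooth model which contains all elements of $S$.

\subsubsection{A recurrence with a source at infinity}
Assume (c). The traces of the $H_n$ on $X_1$ lie in the finite dimensional space
$N^1(X_1)_\Q$. So there are $m\geq1$ and $c_0,\ldots,c_{m-1}\in\Q$ such that
the divisor $N=(H_m-\sum_{j<m}c_jH_j)_{X_1}$ is numerically trivial. We regard
$N$ as a b-divisor living on $X_1$, and set
\begin{equation}
B=H_m-\sum_{j<m}c_jH_j-N.
\end{equation}
Let $E\in S$. Over a neighborhood of the generic point of its center, each $H_j$
is the pull-back of its trace on $X_1$. Hence $\ord_E(B)=0$. Since
$f_*S\subset S$,
\begin{equation}\label{eq:vanishing}
\ord_E((f^n)^*B)=0\qquad(\forall E\in S,\ \forall n\geq0).
\end{equation}

Let $\cF$ be the set of functions which appear in Equation~\eqref{eq:maxmax} for
$D=B$. If $E$ is $\cF$-tame, the sequence $\ord_E((f^n)^*B)$ is eventually
quasi-polynomial. Let $W$ be given by Proposition~\ref{pro:control}, and let
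$\cB$ be the finite set of prime divisors of $W$ which are not good. Define
\begin{equation}
V=N^1(W)_\R\big/\mathrm{Span}(\cB),
\end{equation}
and let $h_n\in V$ be the class of the trace of $H_n$ on $W$. The b-divisor
$(f^n)^*N$ is numerically trivial, and so is its trace. Thus,
by~\eqref{eq:vanishing},
\begin{equation}\label{eq:recurrence}
h_{n+m}-\sum_{j<m}c_jh_{n+j}=\sum_E\ord_E((f^n)^*B)\,[E],
\end{equation}
where $E$ runs over the finitely many $\cF$-tame prime divisors of $W$ outside
$S$. The right hand side is eventually quasi-polynomial. So, for large $n$, the
sequence $(h_n)$ satisfies a homogeneous linear recurrence with constant
coefficients, of some order $m'$.

\subsubsection{Conclusion}
The trace of $H_n$ on $W$ is movable, and the norm of its class in $N^1(W)_\R$
is comparable to $\deg(f^n)$. By Proposition~\ref{pro:control}, the closed
movable cone meets $\mathrm{Span}(\cB)$ only at the origin. By compactness, we
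get $\|h_n\|\asymp\deg(f^n)$.

Submultiplicativity, applied to $f$ and $f^{-1}$, gives
$\deg(f^{n+1})\asymp\deg(f^n)$. So $\deg(f^n)$ is comparable to the norm of the
vector $(h_n,\ldots,h_{n+m'-1})$. For large $n$, these vectors form an orbit of
a linear map. The Jordan normal form gives $\deg(f^n)\asymp n^\ell\mu^n$ for an
integer $\ell\geq0$ and a real number $\mu>0$. Finally $\mu=\lambda_1(f)=1$.
\qed

\begin{rem}\label{rem:open}
Theorems~A and~B and Proposition~\ref{pro:control} apply to all maps of zero
entropy. Weak stability is used only to obtain~\eqref{eq:vanishing}. The
remaining difficulty comes from hypersurfaces which are contracted by all large
iterates, which have infinitely many distinct preimages among the hypersurfaces
of $X$, and whose forward orbits keep returning to the indeterminacy locus.
Such a hypersurface belongs to every admissible set, so it cannot be replaced
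by a tame divisor. We do not know whether every map of zero entropy is weakly
stable.
\end{rem}

\section{Appendix: Proof of Proposition~\ref{pro:picard}}

The ground field is algebraically closed, and all divisors have rational
coefficients. The argument adapts the induction used by Birkar for rationally
connected Calabi--Yau pairs~\cite{BirkarSing} to pairs which are only close to
being Calabi--Yau.

\subsection{Generalized pairs}
A generalized pair $(X,B,M)$ consists of a normal projective variety $X$, a
divisor $B\geq0$ and a nef b-divisor $M$, such that $P=K_X+B+M_X$ is
$\Q$-Cartier (see~\cite{BZ}). Its log discrepancies $a(E)$ are defined by
$P=K_W+\sum_E(1-a(E))E+M$ on high smooth models $W$. It is $\eps$-lc if
$a\geq\eps$, and klt if $a>0$. We call it {\bf $(r,\eps)$-bounded} if it is
$\eps$-lc and $X$ carries a very ample divisor $A$ with $A^{\dim X}\leq r$ and
$A-P$ ample. When $M$ is nef and big, minimal model programs for klt
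generalized pairs reduce to those of~\cite{BCHM}.

Suppose that $(X,B,M)$ is $\eps$-lc, with $\eps>0$ and $\dim X\leq d$. Let
$\pi\colon X\to Z$ be a contraction, possibly birational, such that
$P\sim_\Q\pi^*P_Z$ and $-K_X$ is big over $Z$. We use three results.
\begin{itemize}
\item[(F1)] There is a generalized pair $(Z,B_Z,N)$ with $K_Z+B_Z+N_Z=P_Z$,
whose log discrepancies are $a_Z(v)=\min a(E)/m_E$, the minimum being taken
over all $E$ above $v$ (see \cite[Theorem~1.4]{Filipazzi}).
\item[(F2)] We have $a_Z\geq\eps_1$, for some $\eps_1=\eps_1(d,\eps)>0$ (see
\cite[Theorems~1.1 and~9.3]{BirkarSing}).
\item[(F3)] Assume that $Z$ carries a very ample divisor $A$ with
$A^{\dim Z}\leq r$ and $A-P_Z$ ample. Then the pairs $(X,\Gamma)$, where
$0\leq\Gamma\leq B$ and the non-zero coefficients of $\Gamma$ are $\geq1/2$,
form a log bounded family. Moreover, there is $s=s(d,r,\eps)>0$ such that
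$(X,B+sQ,M)$ is klt for every effective $\Q$-Cartier divisor $Q\sim_\Q B+M_X$
(see \cite[Theorems~2.3 and~2.4]{BirkarFT}).
\end{itemize}

\subsection{Bounded models}

\begin{lem}\label{lem:bounded}
Given $d$ and a rational $\eps\in(0,1]$, there are $\delta,r,\eps'>0$ with the
following property. Let $X$ be smooth and projective of dimension $\leq d$. Let
$B$ be a divisor on $X$ with simple normal crossing support and coefficients in
$[0,1-\eps]$, and let $M$ be a nef divisor on $X$. Assume that $D=K_X+B+M$ is
pseudo-effective, and that $X$ is connected by negative families with
$D\cdot C<\delta$. Set $\beta(E)=\ord_E(B)$ if $E\subset X$, and
$\beta(E)=1-\eps$ if $E$ is exceptional over $X$. Then some model $X'$ carries
an $(r,\eps')$-bounded generalized pair $(X',B',M)$ with
$B'\geq\sum_{E\subset X'}\beta(E)E$.
\end{lem}

\begin{proof}
We argue by induction on $d$. The case of a point is trivial, so we assume
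$\dim X\geq1$. We may add a small ample divisor to $M$. At the end it can be
moved into $B'$, as a general divisor with small coefficients. So we assume that
$M$ is ample on $X$, and that $\delta\leq 1/2$.

\smallskip
{\sl Step 1: the threshold.} Let $t\leq1$ be the least non-negative number for
which $D_t=K_X+t(B+M)$ is pseudo-effective. On a negative family,
\[
0\leq D_t\cdot C=t\,D\cdot C+(1-t)K_X\cdot C<\delta-(1-t).
\]
So $t>1-\delta$. By~\cite{BCHM}, $t$ is rational and $(X,tB,tM)$ has a good
minimal model $X_1$. Let $P_1$ be its log canonical divisor, $a_1$ its log
discrepancy function, and $\pi\colon X_1\to Z$ the contraction defined by
$P_1\sim_\Q\pi^*P_Z$. This pair is $\eps$-lc, $-K_{X_1}$ is big over $Z$, and
$\dim Z<\dim X$. Let $(Z,B_Z,N)$ be given by (F1).

On a log resolution $W\to X$, set $B_W=\sum_{E\subset W}\beta(E)E$. The divisor
$K_W+t(B_W+M)$ is the sum of the pull-back of $D_t$ and of an effective
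exceptional divisor, and the same holds between any two such resolutions of
which one dominates the other. So, if $W$ dominates $X_1$,
\begin{equation}
K_W+t(B_W+M)=P_1+\sum_{E\subset W}F(E)E,
\end{equation}
where $F(E)=a_1(E)-1+t\beta(E)\geq0$. The function $F$ vanishes on the prime
divisors of $X_1$.

\smallskip
{\sl Step 2: coefficients on the base.} Let $v$ be a prime divisor on a smooth
model $Z_1\to Z$, and take $W$ with a morphism to $Z_1$. Let $X_2\to Z_2\to Z_1$
be a good minimal model of $(W,tB_W,tM)$ over $Z_1$, with its associated
contraction. The morphism $Z_2\to Z_1$ is birational. The divisor
$\sum_{E\subset X_2}F(E)E$ is effective and $\Q$-linearly trivial over $Z_2$. So
it is the pull-back of an effective divisor on $Z_2$; let $c(v)$ be the
coefficient of $v$ in this divisor. Since $X_2$ is a minimal model,
\begin{equation}\label{eq:cv}
c(v)=\min_{E \text{ above } v}F(E)/m_E,
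\end{equation}
and the minimum is attained by the divisors of $X_2$ above $v$. The pair induced
on $Z_2$ by (F1) has log discrepancy $a_Z(v)-c(v)$ along $v$. Applying (F2) to
$X_2\to Z_2$, with a rational $\eps_1$, we obtain
\begin{equation}\label{eq:bv}
b(v):=1-a_Z(v)+c(v)\in[0,1-\eps_1].
\end{equation}

\smallskip
{\sl Step 3: induction.} Choose a log resolution $\tilde Z$ of $(Z,B_Z)$ on
which $N$ lives, and such that no prime divisor of $X$ is mapped into a subset
of codimension $\geq2$ of $\tilde Z$. The divisor
\[
\tilde D=K_{\tilde Z}+\sum_{v\subset\tilde Z}b(v)v+N
=P_Z+\sum_{v\subset\tilde Z}c(v)v
\]
is pseudo-effective. Those of our families which are not contracted by $\pi$
give negative families on $\tilde Z$, and these connect $\tilde Z$. On $X$, the
pull-back of $\sum c(v)v$ is at most $\sum F(E)E$, by~\eqref{eq:cv}. Since the
general member $C$ avoids subsets of codimension $2$,
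\[
\tilde D\cdot\pi_*C\leq D_t\cdot C\leq D\cdot C<\delta.
\]
If $\delta$ is small enough, the induction hypothesis for $(d-1,\eps_1)$ gives
an $(r_1,\eps_2)$-bounded pair $(Z',B_{Z'},N)$. By~\eqref{eq:bv}, the
coefficient of $B_{Z'}$ along each $v\subset Z'$ is at least $b(v)$. Let
$P_{Z'}$ be the log canonical divisor of this pair and $a_{Z'}$ its log
discrepancy function. The b-divisor $G=P_{Z'}-P_Z$ satisfies
$\ord_v(G)=a_Z(v)-a_{Z'}(v)$ for all $v$. In particular
\begin{equation}\label{eq:G}
\ord_v(G)\geq c(v)\qquad(\forall v\subset Z').
\end{equation}

\smallskip
{\sl Step 4: lifting.} Set $a'(E)=a_1(E)-\ord_E(\pi^*G)$. If $E$ dominates $Z$,
then $a'(E)\geq\eps$. If $E$ is above $v$, then
$a'(E)\geq m_Ea_{Z'}(v)\geq\eps_2$. Thus $a'\geq\eps_3:=\min(\eps,\eps_2)$.

Take a high log resolution $W$ with a morphism to $Z'$, which contains a divisor
realizing the minimum~\eqref{eq:cv} above each $v\subset Z'$. This is automatic
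for the divisors $v$ that lie on $Z$, so it is a finite condition. Set
\[
\Delta=\sum_{E\subset W}\max\{1-a'(E),t\beta(E)\}\,E.
\]
Then $(W,\Delta,tM)$ is klt and $K_W+\Delta+tM\sim_\Q\pi^*P_{Z'}+F'$, where
\[
F'=\sum_{E\subset W}\max\{0,F(E)-\ord_E(\pi^*G)\}\,E.
\]
Run a minimal model program with scaling over $Z'$. It contracts only
components of $F'$, and it ends with a $\Q$-factorial model $X'$ on which the
image of $F'$ is semiample over $Z'$. On the generic fiber, $F'$ is exceptional
over $X_1$, so its image on $X'$ is vertical. By~\eqref{eq:G}, this image misses
a component above each $v\subset Z'$. Hence it vanishes, by
\cite[Lemma~3.3]{Birkar12}.

We obtain a pair $(X',\Delta',tM)$ whose log canonical divisor is
$\Q$-linearly equivalent to $\pi^*P_{Z'}$ and whose log discrepancy function is
$a'$. Moreover $\Delta'\geq t\sum_{E\subset X'}\beta(E)E$, and $-K_{X'}$ is big
over $Z'$.

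\smallskip
{\sl Step 5: back to $t=1$.} Set $B'=\Delta'/t$. Let $M'$ be the trace on $X'$
of an effective divisor on $X$ which is $\Q$-linearly equivalent to $M$. Apply
(F3) to $Q=\Delta'+tM'$, with $s=s(d,r_1,\eps_3)$. We decrease $\delta$ so that
$1/t-1\leq s/2$. By convexity, $(X',\Delta'+(1/t-1)Q,tM)$ is $(\eps_3/2)$-lc.
The log discrepancies of $(X',B',M)$ are at least as large, so this pair is
$(\eps_3/2)$-lc too.

Let $A$ be the bounded very ample divisor on $Z'$, chosen general in its linear
system. By (F3), applied to the boundary $\Delta'+\frac12\pi^*A$, the pair
$(X',\frac12\pi^*A)$ is log bounded. So there is a very ample divisor $A'$ of
bounded degree on $X'$ such that $A'-\pi^*A$ and $A'+K_{X'}$ are ample. The log
canonical divisor of $(X',B',M)$ is
\[
P'\sim_\Q t^{-1}\pi^*P_{Z'}-(t^{-1}-1)K_{X'}.
\]
Since $1\leq t^{-1}\leq2$, the divisor $3A'-P'$ is ample.
\end{proof}

\subsection{End of the proof}
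Apply Lemma~\ref{lem:bounded} with $B=0$ and $\eps=1$. Let $P'$ and $a$ be the
log canonical divisor and the log discrepancy function of $(X',B',M)$. On a high
smooth model $W$ we have $K_W+M=P'+\sum_E(a(E)-1)E$.

If $\Gamma\sim_\Q K_W+M$ is effective, then $\Gamma-\sum_E(a(E)-1)E$ is the
pull-back of its image $\Gamma_{X'}+B'$, hence is effective. So
$\ord_E(\Gamma)\geq a(E)-1$. Since $K+M$ is big, it follows that $a(E)\leq1$ for
all $E\in S(M)$.

By \cite[\S~4]{BZ}, there is a $\Q$-factorial model $X''\to X'$ which extracts
exactly the elements of $S(M)$ that are not on $X'$. Its crepant boundary is
effective. By (F3), applied to the birational contraction $X''\to X'$, the
variety $X''$ lies in a bounded family that depends only on $d$. Every element
of $S(M)$ is a divisor of $X''$, so $\rho(M)\leq\rho(X'')$, and this number is
bounded. \qed

\end{document}
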